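\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Mod}{{\rm Mod}}
\newcommand{\ch}{{\bf H}^2_{\C}}
\newcommand{\n}{{\bf n}}
\newcommand{\br}{{\bf r}}
\newcommand{\bo}{{\bf o}}
\newcommand{\bv}{{\bf v}}
\newcommand{\bw}{{\bf w}}
\newcommand{\bx}{{\bf x}}
\newcommand{\by}{{\bf y}}
\newcommand{\Pf}{{\sc Proof}. }
\newcommand{\EPf}{\hbox{}\hfill$\Box$\vspace{.4cm}}

\title{Convex cocompact surface subgroups of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the mapping class group of the five-punctured sphere contains a convex cocompact copy of the $(3,3,5)$ triangle reflection group. As a consequence, the mapping class group of every surface of complexity at least two contains a convex cocompact closed surface group. In particular, for every $g\geqslant 2$ there is a surface bundle over a closed surface, with fiber of genus $g$, whose fundamental group is Gromov hyperbolic. The triangle group is generated by complex reflections in a lattice of ${\rm PU}(2,1)$, and the proof reduces to a short computation in a cyclotomic field.
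\end{abstract}

\section{Introduction}

This paper is about extensions of surface groups and their large scale geometry. Throughout, $S_{g,n}$ is the oriented surface of genus $g$ with $n$ punctures, $\Mod(S_{g,n})$ is its mapping class group, and $\T(S_{g,n})$ is its Teichm\"uller space with the Teichm\"uller metric. We write $S_g$ for $S_{g,0}$.

When $g\geqslant 2$, a subgroup $G<\Mod(S_g)$ determines an extension
\begin{equation}\label{eq:ext}
1\longrightarrow \pi_1(S_g)\longrightarrow E_G\longrightarrow G\longrightarrow 1 .
\end{equation}
If $G$ is infinite cyclic, then $E_G$ is the fundamental group of a fibered $3$-manifold. By Thurston's theorem, this manifold is hyperbolic exactly when $G$ is generated by a pseudo-Anosov class. Mosher~\cite{mosher} found free groups $G$ of higher rank for which $E_G$ is Gromov hyperbolic.

Farb and Mosher~\cite{fm} isolated the relevant property of $G$, which they called convex cocompactness: the orbits of $G$ in Teichm\"uller space should be quasiconvex. They proved that it is necessary for the hyperbolicity of $E_G$, and Hamenst\"adt~\cite{ham} proved that it is sufficient (see also~\cite{ms}). Farb and Mosher asked whether every convex cocompact subgroup is virtually free, and in particular whether a closed surface group can be convex cocompact. The second question amounts to the older problem of finding a surface bundle over a surface with hyperbolic fundamental group; see~\cite{reid} for a survey.

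Every element of infinite order in a convex cocompact subgroup is pseudo-Anosov, and this weaker condition is already hard to achieve with a surface group. Leininger and Reid~\cite{lr} built surface subgroups that satisfy it apart from a single conjugacy class of cyclic subgroups. The first purely pseudo-Anosov closed surface groups were found by Kent and Leininger~\cite{kl}. They lie in $\Mod(S_{1,3})$ and in $\Mod(S_g)$ for $g\geqslant 4$, and come from a representation of the figure-eight knot group. The associated bundles are atoroidal, but~\cite{kl} leaves open whether their fundamental groups are hyperbolic. We know of no earlier convex cocompact subgroup that is not virtually free.

Our main result concerns the cocompact reflection group of the real hyperbolic plane
$$
\Delta=\bigl\langle\, s_1,s_2,s_3\ \big|\ s_1^2=s_2^2=s_3^2=(s_1s_2)^5=(s_1s_3)^3=(s_2s_3)^3=id\,\bigr\rangle .
$$

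\begin{theorem}\label{thm:main}
$\Mod(S_{0,5})$ contains a convex cocompact subgroup isomorphic to $\Delta$.
\end{theorem}

The five-punctured sphere has the smallest complexity for which such a statement can hold. By passing to branched covers, we settle the question for all surfaces.

\begin{theorem}\label{thm:all}
$\Mod(S_{g,n})$ contains a convex cocompact subgroup isomorphic to the fundamental group of a closed orientable surface of genus at least two if and only if $3g-3+n\geqslant 2$.
\end{theorem}

\begin{theorem}\label{thm:bundle}
For every $g\geqslant 2$, there is an $S_g$-bundle over a closed orientable surface of genus at least two whose total space has Gromov hyperbolic fundamental group.
\end{theorem}

We do not address whether these $4$-manifolds carry Riemannian metrics of negative curvature.

The proof takes place in the complex hyperbolic plane $\ch$. The moduli space of five points on the projective line is the quotient of $\ch\setminus\Hh$ by a lattice $\Gamma$, where $\Hh$ is a union of mirrors of complex reflections. Inside $\Gamma$ we exhibit three further complex reflections that satisfy the relations of $\Delta$. They preserve a surface made of totally real triangles. We show that this surface avoids $\Hh$, so the action of $\Delta$ lifts to Teichm\"uller space. We then show that the orbits of $\Delta$ in $\ch$ are quasi-isometrically embedded, and that each mirror in $\Hh$ has finite stabilizer in $\Delta$. These two facts make the lifted group undistorted and purely pseudo-Anosov. A theorem of Bestvina, Bromberg, Kent and Leininger~\cite{bbkl} then gives convex cocompactness.

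The method shares its setting with the construction of lattices by Deraux, Parker and Paupert~\cite{dpp}. They take a group generated by three complex reflections, organize its action around the cosets of a finite subgroup, and deduce global properties from finitely many local conditions that can be checked in a number field. Our argument has a similar shape but a different goal. Our local conditions have to hold for infinitely many mirrors at once. The Galois conjugate of the Hermitian form, which serves in~\cite{dpp} to test arithmeticity, is what cuts them down to a list of four numbers.

Two other sources should be mentioned. Our triangle group belongs to the family studied by Parker, Wang and Xie~\cite{pwx}, who proved discreteness and faithfulness using a Dirichlet domain centered at the point that we use as base point. We do not rely on their result, since our estimates recover it for this group. To pass from local to global statements we use, in place of the Poincar\'e polyhedron theorem, an elementary case of the combinatorial Morse theory of Bestvina and Brady~\cite{bb}.

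Sections~\ref{sec:chg} and~\ref{sec:discrete} contain background and the Morse lemma. In Section~\ref{sec:surface} we construct the invariant surface and prove that it avoids $\Hh$. In Section~\ref{sec:applying} we check the hypotheses of the Morse lemma and deduce Theorem~\ref{thm:main}. Theorems~\ref{thm:all} and~\ref{thm:bundle} are proved in Section~\ref{sec:covers}. All the computations can be done by hand; decimal values are collected in Section~\ref{sec:data}.

\section{Complex hyperbolic geometry}\label{sec:chg}

We fix notation for the complex hyperbolic plane and for the number field that we need. A general reference is~\cite{goldman}.

\subsection{The complex hyperbolic plane}

Put
$$
u=e^{i\pi/5},\qquad \varphi=u+\overline u=\frac{1+\sqrt5}{2},
$$
so that $u^2=\varphi u-1$ and $\varphi^2=\varphi+1$. We equip $\C^3$ with the Hermitian form
$$
\langle \bx,\by\rangle=x_1\overline y_1+x_2\overline y_2-\varphi^{-1}x_3\overline y_3 ,
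$$
of signature $(2,1)$. The points of $\ch$ are the negative lines in $\C^3$, and their distance is given by
\begin{equation}\label{eq:dist}
\cosh^2\left(\frac{d(x,y)}2\right)=\frac{|\langle \bx,\by\rangle|^2}{\langle \bx,\bx\rangle\langle \by,\by\rangle}.
\end{equation}
The {\bf mirror} of a positive vector $\n$ is the set of negative lines in $\n^\perp$. If $\langle\n,\n\rangle=2$, then
$$
R_\n(\bx)=\bx-\langle \bx,\n\rangle\n
$$
is the complex reflection of order two in this mirror. Suppose that two such vectors satisfy $|\langle\n,\n'\rangle|=2\cos(\pi/m)$. Then $R_\n R_{\n'}$ has eigenvalues $1,e^{\pm2\pi i/m}$, and order $m$.

\subsection{Arithmetic issues}\label{sec:arith}

Let $\Oo=\Z[u]$, the ring of integers of the fifth cyclotomic field. Its units are the numbers $u^j\varphi^k$. The prime above $5$ is $(1+u)$, with residue field $\F_5$. The only other proper ideals of absolute norm less than $23$ are the four primes of norm $11$ and the prime $(2)$, of norm $16$.

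Let $L=\Oo^3$. We write $x\mapsto x^\tau$ for the Galois automorphism with $u^\tau=u^3$. It sends $\sqrt5$ to $-\sqrt5$ and $-\varphi^{-1}$ to $\varphi$, so the conjugate of our Hermitian form is positive definite. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:cs}
\bigl|\langle \bx,\by\rangle^\tau\bigr|^2\leqslant \langle \bx,\bx\rangle^\tau\,\langle \by,\by\rangle^\tau
\qquad(\bx,\by\in L).
\end{equation}
Recall also that only finitely many $t\in\Oo$ satisfy given bounds on both $|t|$ and $|t^\tau|$.

\begin{dfn}
A {\bf root} is a vector $\br\in L$ with $\langle\br,\br\rangle=1$. We denote by $\Hh\subset\ch$ the union of the mirrors of all roots, and by $\Gamma$ the image in ${\rm PU}(2,1)$ of the unitary group ${\rm U}(L)$.
\end{dfn}

\section{Discrete groups and mapping class groups}\label{sec:discrete}

\subsection{Convex cocompact subgroups}

A finitely generated subgroup of $\Mod(S_{g,n})$ is {\bf convex cocompact} if one of its orbits in $\T(S_{g,n})$ is quasiconvex. This property is unaffected by passing to a subgroup or an overgroup of finite index. A finitely generated subgroup is {\bf undistorted} if its inclusion is a quasi-isometric embedding for the word metrics. We use the following two theorems.

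\begin{theorem}[\cite{bbkl}]\label{thm:bbkl}
A finitely generated, undistorted subgroup of a mapping class group, all of whose non-trivial elements are pseudo-Anosov, is convex cocompact.
\end{theorem}

\begin{theorem}[\cite{ham,ms}]\label{thm:ham}
If $g\geqslant2$ and $G<\Mod(S_g)$ is convex cocompact, then the group $E_G$ in~\eqref{eq:ext} is Gromov hyperbolic.
\end{theorem}

\subsection{Five points on the projective line}

The periods of the curves $y^5=(x-a_1)\cdots(x-a_5)$ give a classical uniformization of the moduli space of five unordered points. It is the case of five equal weights $2/5$ in the theory of Deligne and Mostow~\cite{dm,mostow}. The identification of the monodromy group with the full group $\Gamma$ goes back to Shimura~\cite{shimura} and Yamazaki and Yoshida~\cite{yy}; see also~\cite{dgf}, where the same lattice $L$ is used.

\begin{theorem}\label{thm:dm}
There are a surjective homomorphism $\mu:\Mod(S_{0,5})\to\Gamma$ and a $\mu$-equivariant covering map
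$$
\T(S_{0,5})\longrightarrow \ch\setminus\Hh
$$
whose deck group is $\ker\mu$. The image under $\mu$ of the Dehn twist about any essential simple closed curve is a complex reflection of order five in the mirror of a root.
\end{theorem}

\subsection{A Morse lemma}

Let $X$ be the triangulation of the plane with ten triangles at each vertex, and let $d_X$ be the graph distance on its vertices. The neighbors of a vertex $w$ form a cycle of length ten, and we denote by $d_w$ the distance in this cycle. When $d_w(v,v')=2$, we call the neighbor of $w$ that lies between $v$ and $v'$ the {\bf middle vertex}.

\begin{dfn}
Let $\eta\geqslant1$. A positive function $f$ on the vertices of $X$ satisfies {\bf condition $(M_\eta)$} if the following holds whenever $v,v'$ are neighbors of a vertex $w$ with $f(v),f(v')\leqslant\eta f(w)$:
\begin{enumerate}
\item $d_w(v,v')\leqslant2$;
\item if $d_w(v,v')=2$, then the middle vertex $m$ satisfies $f(m)<f(w)/\eta$.
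\end{enumerate}
\end{dfn}

Note that $(M_\eta)$ implies $(M_1)$.

\begin{lemma}\label{lem:morse}
Suppose that $f$ satisfies $(M_\eta)$ and takes only finitely many values below any given bound. Then:
\begin{enumerate}
\item every non-empty set $\{f\leqslant c\}$ spans a connected subgraph;
\item the set where $f$ attains its minimum is finite;
\item if $\eta>1$ and $f$ is minimal at $o$, then $f(v)\geqslant\eta^{d_X(v,o)-1}f(o)$ for every vertex $v$.
\end{enumerate}
\end{lemma}

\Pf
(1) Fix two vertices of $\{f\leqslant c\}$. Among the edge paths joining them, choose one on which the maximum of $f$ is as small as possible and, subject to this, is attained as few times as possible. Suppose that this maximum exceeds $c$. It is attained at an interior vertex $w$ of the path, preceded by $v$ and followed by $v'$. By $(M_1)$ we have $d_w(v,v')\leqslant2$. If $v$ and $v'$ are equal or adjacent, we can remove $w$ from the path. Otherwise we can replace $w$ by the middle vertex, where $f$ is strictly smaller. Both operations contradict the choice of path.

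(2) The minimum set is connected by~(1). If $w$ and two of its neighbors lie in this set, then those neighbors are equal or adjacent, since a middle vertex would have a smaller value. So the minimum set spans a complete graph, and it is finite.

(3) We claim that every $v$ with $d_X(v,o)\geqslant2$ has a neighbor where $f\leqslant f(v)/\eta$. Let $v,w,v',\dots,o$ be a shortest path from $v$ to $o$ inside $\{f\leqslant f(v)\}$. If $f(w)\leqslant f(v)/\eta$, we are done. If not, then $f(v')\leqslant f(v)<\eta f(w)$. The vertices $v$ and $v'$ are neither equal nor adjacent, so $d_w(v,v')=2$. The middle vertex $m$ is a neighbor of $v$, and $f(m)<f(w)/\eta\leqslant f(v)/\eta$. This proves the claim. Starting from $v$, it can be applied at least $d_X(v,o)-1$ times in succession, which gives~(3).
\EPf

\section{Construction of the invariant surface}\label{sec:surface}

We first define the action of $\Delta$ on $L$ and an equivariant map $X\to\ch$. We then determine which small values a root can take on the vertices of $X$, and deduce that the image of $X$ is disjoint from $\Hh$.

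\subsection{Generators}

Consider the following vectors of $L$:
$$
\n_1=\begin{bmatrix}1\\-1\\0\end{bmatrix},\quad
\n_2=\begin{bmatrix}-\varphi\\0\\1\end{bmatrix},\quad
\n_3=\begin{bmatrix}u^2\\ \varphi u\\-\varphi u^3\end{bmatrix},\quad
\bo=\begin{bmatrix}1\\1\\-\varphi^2\end{bmatrix}.
$$
They satisfy $\langle\n_j,\n_j\rangle=2$ and
\begin{equation}\label{eq:gram}
\langle\n_1,\n_2\rangle=-\varphi,\qquad \langle\n_3,\n_1\rangle=-1,\qquad \langle\n_3,\n_2\rangle=-u .
\end{equation}
Hence $s_j\mapsto R_j=R_{\n_j}$ defines a homomorphism $\rho:\Delta\to{\rm U}(L)$. If $u$ were replaced by $1$ in~\eqref{eq:gram}, we would have the Gram matrix of the usual real representation of $\Delta$.

The remaining inner products are
$$
\langle\bo,\bo\rangle=-\sqrt5,\qquad \langle\n_1,\bo\rangle=\langle\n_2,\bo\rangle=0,\qquad \langle\n_3,\bo\rangle=\varphi+\overline u .
$$
We set
$$
\varpi=\varphi+\overline u,\qquad N=|\varpi|^2=1+2\varphi^2=4+\sqrt5,\qquad b=N+\sqrt5=2\varphi^3 .
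$$
The element $\varpi$ generates a prime ideal of norm $11$. Modulo this ideal we have $\varphi\equiv4$ and $u\equiv8$. In particular, the tenth roots of unity represent all the non-zero classes.

\subsection{Geometric realization}

View $\Delta$ as the reflection group of a real hyperbolic triangle with angles $\pi/5,\pi/3,\pi/3$. Let $o$ be the vertex of that triangle fixed by the dihedral group $D=\langle s_1,s_2\rangle$. The orbit of $o$ is the vertex set of a regular tiling by triangles, with ten at each vertex, and we identify this tiling with $X$. Thus $\Delta$ acts on $X$ properly and cocompactly. The neighbors of $o$ are the ten vertices $gs_3o$ with $g\in D$, and $d_o(gs_3o,g's_3o)$ is the word length of $g^{-1}g'$ in $s_1,s_2$.

Since $R_1$ and $R_2$ fix $\bo$, we can attach to each vertex $v=go$ the vector $\bv=\rho(g)\bo\in L$. We use bold letters in this way throughout. From
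\begin{equation}\label{eq:R3}
R_3\bo=\bo-\overline\varpi\,\n_3
\end{equation}
we obtain
\begin{equation}\label{eq:adj}
\langle\bv,\bv\rangle=-\sqrt5,\qquad \langle\bv,\bw\rangle=-b\quad\hbox{for adjacent vertices } v,w .
\end{equation}
So every convex combination of the three vectors of a triangle is a negative vector. Extending linearly over triangles and projectivizing, we get a continuous $\rho$-equivariant map
$$
\Phi:X\longrightarrow\ch .
$$

Given $\br\in\C^3$, we define its {\bf value} at the vertex $v$ to be
$$
t(v)=\langle\br,\bv\rangle .
$$
By~\eqref{eq:adj}, the Gram matrix of a triangle is $NI-bJ$, where all entries of $J$ equal $1$. Inverting this matrix, we find that the values $t_0,t_1,t_2$ of a root at the vertices of any triangle satisfy
\begin{equation}\label{eq:tri}
|t_0|^2+|t_1|^2+|t_2|^2-\kappa\,|t_0+t_1+t_2|^2=N,\qquad \kappa=\frac{b}{3b-N}.
\end{equation}
For $z\in\C$, the minimum of $|t|^2-\kappa|z+t|^2$ over $t\in\C$ is $-\lambda|z|^2$, where $\lambda=\kappa/(1-\kappa)$. Hence the values of a root at the ends of any edge satisfy
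\begin{equation}\label{eq:edge}
|t_0|^2+|t_1|^2-\lambda\,|t_0+t_1|^2\leqslant N .
\end{equation}
We have $0.44<\kappa<0.45$ and $0.79<\lambda<0.8$.

\subsection{Small values of roots}

Let $\br$ be a root. By~\eqref{eq:R3}, its values at adjacent vertices differ by $\varpi$ times an element of $\Oo$. So all its values are congruent modulo $\varpi$. Multiplying $\br$ by a tenth root of unity does not change its mirror or the moduli of its values. We may therefore assume that $\br$ is {\bf normalized}: its values are either all $\equiv0$ or all $\equiv1$ modulo $\varpi$.

\begin{lemma}\label{lem:values}
Let $t$ be a value of a normalized root, with $|t|^2<10$. If $t\equiv0$, then $t=\varpi u^j$ for some $j$. If $t\equiv1$, then $t$ is one of the four numbers below.
$$
\begin{array}{c|cccc}
t & 1 & -\varphi u & \varphi+u & \varphi^2u^2\\ \hline
|t|^2 & 1 & \varphi^2 & N & \varphi^4
\end{array}
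$$
In particular, every value of a root has modulus at least $1$.
\end{lemma}

\Pf
We first show that $t$ is prime to $1+u$. Since $\Delta$ permutes the roots, it is enough to consider the value at $o$. Modulo $1+u$ we have $\varphi\equiv3$. The form becomes $x^2+y^2-2z^2$ over $\F_5$, and $\bo$ becomes $(1,1,1)$. A vector orthogonal to $(1,1,1)$ satisfies $2z=x+y$, so its norm is $3(x-y)^2$. This is never equal to $1$ in $\F_5$.

Put $\nu=|t|^2$. By~\eqref{eq:cs} we have $\nu^\tau\leqslant\sqrt5$, so the absolute norm $\nu\nu^\tau$ of $t$ is less than $23$. By Section~\ref{sec:arith}, it equals $1$, $11$ or $16$.
\begin{itemize}
\item If the norm is $1$, then $\nu=\varphi^{2k}$ and $1/\sqrt5\leqslant\nu<10$. So $\nu\in\{1,\varphi^2,\varphi^4\}$.
\item If the norm is $16$, then $\nu=4\varphi^{2k}$ and $16/\sqrt5\leqslant\nu<10$. This is impossible, because $4\varphi^2>10$.
\item If the norm is $11$, then $\nu=(4\pm\sqrt5)\varphi^{2k}$ and $4.9<11/\sqrt5\leqslant\nu<10$. The numbers of this form closest to that interval are $4.61\ldots$, $6.23\ldots$ and $12.09\ldots$, so $\nu=N$.
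\end{itemize}
It follows that $t$ is a tenth root of unity times one of $1,\varphi,\varphi^2,\varpi,\overline\varpi$. Apart from the multiples of $\varpi$, each of these orbits has exactly one element congruent to $1$. Using $\varphi\equiv4$ and $u\equiv8$, one checks that these are the four listed numbers.
\EPf

\begin{lemma}\label{lem:acute}
Suppose that the values $t_0,t_1,t_2$ of a root on a triangle all satisfy $|t_j|^2<10$. Then ${\rm Re}(t_j\overline t_k)>0$ for all $j,k$.
\end{lemma}

\Pf
Normalize the root. Suppose first that the values are $\equiv0$, so that $t_j=\varpi\epsilon_j$ with $\epsilon_j$ a root of unity. Then~\eqref{eq:tri} gives
$$
|\epsilon_0+\epsilon_1+\epsilon_2|^2=2/\kappa=6-N\varphi^{-3}.
$$
Applying $\tau$, we get a sum of three roots of unity whose squared modulus is $6+(4-\sqrt5)\varphi^3>9$. This is absurd, so the values are $\equiv1$.

We claim that $-\varphi u$ does not occur. We have
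$$
|-\varphi u+\varphi^2u^2|^2=\varphi^2,\qquad |-\varphi u+\varphi+u|^2=3-\varphi .
$$
For these two pairs, the left hand side of~\eqref{eq:edge} is $\varphi^2+\varphi^4-\lambda\varphi^2>7$ and $\varphi^2+N-\lambda(3-\varphi)>7$ respectively. Since $N<7$, neither pair occurs on an edge. So if one value is $-\varphi u$, then all three belong to $\{1,-\varphi u\}$. According as $-\varphi u$ occurs once, twice or three times, the left hand side of~\eqref{eq:tri} is at most $2+\varphi^2$, equals $N-\kappa|1-2\varphi u|^2$, or equals $(3-9\kappa)\varphi^2$. All three numbers are less than $N$, which proves the claim.

The remaining values $1$, $\varphi+u$ and $\varphi^2u^2$ have arguments in $[0,2\pi/5]$.
\EPf

\subsection{The surface avoids the mirrors}

\begin{proposition}\label{prop:avoid}
$\Phi(X)$ is disjoint from $\Hh$.
\end{proposition}

\Pf
Suppose that the mirror of a root meets the image of a triangle. Then $0$ lies in the convex hull of the corresponding values $t_0,t_1,t_2$. Write $t_j=a_je_j$ with $|e_j|=1$, ordered so that $a_0\geqslant a_1\geqslant a_2\geqslant1$. The points $e_j$ cut the unit circle into arcs of lengths $\theta_0,\theta_1,\theta_2\leqslant\pi$. Therefore
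$$
|e_0+e_1+e_2|^2=1-8\cos\frac{\theta_0}2\cos\frac{\theta_1}2\cos\frac{\theta_2}2\leqslant1 .
$$
Since $t_0+t_1+t_2=a_2(e_0+e_1+e_2)+(a_0-a_2)e_0+(a_1-a_2)e_1$, we get
$$
|t_0+t_1+t_2|\leqslant a_0+a_1-a_2 .
$$
Substitute this in~\eqref{eq:tri}, minimize over $a_1$, and use $a_2\geqslant1$. The result is
$$
N\geqslant a_0^2+a_2^2-\lambda(a_0-a_2)^2\geqslant a_0^2+1-\lambda(a_0-1)^2 .
$$
The last expression increases with $a_0$, and exceeds $7$ when $a_0^2=10$. Hence $a_0^2<10$. By Lemma~\ref{lem:acute}, the three values lie in an open half-plane bounded by a line through $0$. This is a contradiction.
\EPf

\section{Applying the Morse lemma}\label{sec:applying}

We apply Lemma~\ref{lem:morse} to $f=|t|$, first for $\br=\bo$ and then for $\br$ a root. In both cases the values lie in $\Oo$, and their conjugates are bounded by~\eqref{eq:cs}. So $f$ takes finitely many values below any bound, and it remains to check condition $(M_\eta)$.

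\subsection{Hypotheses - the basic inequality}

Let $v,v'$ be neighbors of $w$ with $j=d_w(v,v')\geqslant2$, and put $G=-\langle\bv,\bv'\rangle$. To compute $G$, we may take $w=o$, $v=s_3o$ and $v'=gs_3o$, where $g\in D$ has length $j$. Then~\eqref{eq:R3} gives
$$
G=\sqrt5+N\bigl(2-\langle\n_3,\rho(g)\n_3\rangle\bigr).
$$

If $j$ is odd, then $\rho(g)$ is a reflection $R_\n$, and $G=\sqrt5+N|\langle\n_3,\n\rangle|^2$. Here $\n$ is $\n_1+\varphi\n_2$ or $\varphi\n_1+\n_2$ for $j=3$, and $\n=\varphi(\n_1+\n_2)$ for $j=5$.

If $j$ is even, then $\rho(g)=R^{\pm j/2}$ with $R=R_1R_2$. Put $c_k=\langle\n_3,R^k\n_3\rangle$. We have
$$
c_1=\langle\n_3+\n_1,\n_3+u\n_2\rangle=-\varphi\overline u .
$$
The map $R+R^{-1}-\varphi^{-1}I$ vanishes on $\bo^\perp$ and multiplies $\bo$ by $\sqrt5/\varphi$. Hence $c_2+c_0-\varphi^{-1}c_1=-N/\varphi$, that is, $c_2=-\overline u-2-N/\varphi$.

This gives the values of $G$ in Table~\ref{tab:G}. In every case $|G|>\sqrt5$, so the plane $\Pi$ spanned by $\bv$ and $\bv'$ has signature $(1,1)$. By~\eqref{eq:adj}, the orthogonal projection of $\bw$ onto $\Pi$ is
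$$
\bw_\Pi=\alpha\bv+\overline\alpha\bv',\qquad \alpha=\frac{b\,(\overline G-\sqrt5)}{|G|^2-5}.
$$
The vector $\bw-\bw_\Pi$ has square norm $\delta=2b\,{\rm Re}(\alpha)-\sqrt5$. We also set $\beta=2/(|G|+\sqrt5)$.

\begin{table}[htbp]
$$
\begin{array}{|c|l|c|c|c|}\hline
j & G & 2|\alpha| & \delta & \beta\\ \hline
2 & \sqrt5+2N+\varphi Nu^{\pm1} & <0.66 & <3.12 & <0.078\\
3 & \sqrt5+N^2 & \in(0.39,\,0.391) & \in(1.07,\,1.075) & <0.047\\
4 & \sqrt5+4N+\varphi^{-1}N^2+Nu^{\pm1} & <0.29 & <0.21 & <0.035\\
5 & \sqrt5+\varphi^2(2+\varphi)N & <0.29 & <0.21 & <0.035\\ \hline
\end{array}
$$
\caption{Constants attached to two neighbors at distance $j$. In all cases $\delta>0$.}\label{tab:G}
\end{table}

\begin{lemma}\label{lem:basic}
Let $\br\in\C^3$, suppose that $|t(v)|,|t(v')|\leqslant a$, and put $\sigma=\langle\br,\bw_\Pi\rangle$. Then
\begin{equation}\label{eq:basic}
|\sigma|\leqslant2|\alpha|a,\qquad \langle\br,\br\rangle\geqslant\frac{|t(w)-\sigma|^2}{\delta}-\beta a^2 .
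\end{equation}
If $j=2$ and $m$ is the middle vertex, then $\sigma=(t(w)+t(m))/2$, and so
\begin{equation}\label{eq:par}
|t(w)-\sigma|^2=\tfrac12\bigl(|t(w)|^2+|t(m)|^2\bigr)-|\sigma|^2 .
\end{equation}
\end{lemma}

\Pf
The bound on $\sigma$ is clear. The projection of $\br$ onto $\Pi^\perp$ has square norm $|t(w)-\sigma|^2/\delta$. Inverting the Gram matrix of $\bv,\bv'$, we see that its projection onto $\Pi$ has square norm at least
$$
\frac{\sqrt5\,\bigl(|t(v)|^2+|t(v')|^2\bigr)-2|G|\,|t(v)|\,|t(v')|}{|G|^2-5}\geqslant-\beta\,|t(v)|\,|t(v')| .
$$
This proves~\eqref{eq:basic}.

For $j=2$ we may take $w=o$, $m=s_3o$, $v=s_1s_3o$ and $v'=s_2s_3o$. For $k=1,2$ we have $s_3s_ks_3o=s_ks_3s_ko=s_ks_3o$. So $R_3$ fixes $\bv$ and $\bv'$, and $\Pi=\n_3^\perp$. Hence $\bw_\Pi=(\bo+R_3\bo)/2$. Equation~\eqref{eq:par} is the parallelogram law.
\EPf

\subsection{Hypotheses - negative vectors}

\begin{proposition}\label{prop:neg}
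If $\langle\br,\br\rangle<0$, then $f=|t|$ satisfies $(M_\eta)$ with $\eta=1.01$.
\end{proposition}

\Pf
Put $s=|t(w)|$, which is positive since two negative vectors are never orthogonal. We use Lemma~\ref{lem:basic} with $a=\eta s$. If $j\geqslant3$, it gives
$$
\langle\br,\br\rangle\geqslant\left(\frac{(1-0.391\,\eta)^2}{1.075}-0.047\,\eta^2\right)s^2>0 .
$$
If $j=2$ and $|t(m)|\geqslant s/\eta$, it gives
$$
\langle\br,\br\rangle\geqslant\left(\frac{(1+\eta^{-2})/2-(0.66\,\eta)^2}{3.12}-0.078\,\eta^2\right)s^2>0 .
$$
Both conclusions contradict the hypothesis.
\EPf

\subsection{Hypotheses - roots}

\begin{proposition}\label{prop:root}
If $\br$ is a root, then $f=|t|$ satisfies $(M_1)$.
\end{proposition}

\Pf
Normalize $\br$, and put $s=|t(w)|\geqslant1$. Suppose that $|t(v)|,|t(v')|\leqslant s$. We use Lemma~\ref{lem:basic} with $a=s$.

\smallskip
\noindent{\bf Case $j=4$ or $5$:} We get
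$$
1\geqslant\left(\frac{0.71^2}{0.21}-0.035\right)s^2>2 ,
$$
so this case does not occur.

\smallskip
\noindent{\bf Case $j=3$:} We get $1\geqslant(0.609^2/1.075-0.047)s^2$, hence $s^2<3.4$. By Lemma~\ref{lem:values}, the values $t(w),t(v),t(v')$ belong to $\{1,-\varphi u\}$. Here $G$ and $\alpha$ are real and positive, and $\sigma=\alpha(t(v)+t(v'))$.

Suppose that the three values are equal. Then the projection of $\br$ onto $\Pi$ has square norm $-\beta s^2<0$. Therefore
$$
\langle\br,\br\rangle<\frac{(1-2\alpha)^2s^2}{\delta}<\frac{0.61^2\varphi^2}{1.07}<1 .
$$

Otherwise $t(w)=-\varphi u$, and at least one of $t(v),t(v')$ equals $1$. The component of $\sigma$ in the direction of $t(w)$ is then at most $\alpha(\varphi-\cos(\pi/5))<0.16$. So $|t(w)-\sigma|>1.45$, and
$$
\langle\br,\br\rangle>\frac{1.45^2}{1.075}-0.047\,\varphi^2>1 .
$$
Thus this case does not occur either.

\smallskip
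\noindent{\bf Case $j=2$:} Suppose that $|t(m)|\geqslant s$. By~\eqref{eq:basic} and~\eqref{eq:par},
$$
1\geqslant\frac{\frac12|t(m)|^2+(\frac12-0.66^2)s^2}{3.12}-0.078\,s^2\geqslant0.16\,|t(m)|^2-0.058\,s^2>\frac{|t(m)|^2}{10}.
$$
So all three values on the triangle $w,m,v$ satisfy $|t|^2<10$, and Lemma~\ref{lem:acute} gives ${\rm Re}\bigl(t(w)\overline{t(m)}\bigr)>0$. On the other hand,
$$
|t(w)+t(m)|^2=4|\sigma|^2\leqslant1.32^2s^2<|t(w)|^2+|t(m)|^2 ,
$$
which gives the opposite sign. Hence $|t(m)|<s$, as required.
\EPf

\subsection{Conclusion - lifting to the mapping class group}\label{sec:lift}

We now begin the proof of Theorem~\ref{thm:main}. Let $\overline\rho:\Delta\to\Gamma$ be the projectivization of $\rho$. By Proposition~\ref{prop:avoid}, $\Phi$ maps $X$ into $\ch\setminus\Hh$. Since $X$ is simply connected, Theorem~\ref{thm:dm} provides a lift $\widetilde\Phi:X\to\T(S_{0,5})$.

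Given $g\in\Delta$, choose $\gamma\in\Mod(S_{0,5})$ with $\mu(\gamma)=\overline\rho(g)$. Both $\widetilde\Phi\circ g$ and $\gamma\circ\widetilde\Phi$ are lifts of $\Phi\circ g$, so they differ by a unique element of $\ker\mu$. In other words, there is a unique $\iota(g)\in\Mod(S_{0,5})$ such that
$$
\mu(\iota(g))=\overline\rho(g),\qquad \widetilde\Phi\circ g=\iota(g)\circ\widetilde\Phi .
$$
By uniqueness, $\iota:\Delta\to\Mod(S_{0,5})$ is a homomorphism.

\begin{proposition}\label{prop:undist}
The homomorphism $\iota$ is injective, and its image is undistorted.
\end{proposition}

\Pf
Take $\br=\bo$. By~\eqref{eq:dist}, the function $|t|/\sqrt5$ is the hyperbolic cosine of half the distance to $\Phi(o)$, so it is minimal at $o$. Proposition~\ref{prop:neg} and Lemma~\ref{lem:morse}(3) give
$$
\cosh\left(\frac{d\bigl(\Phi(o),\overline\rho(g)\Phi(o)\bigr)}2\right)\geqslant1.01^{\,d_X(o,go)-1}\qquad(g\in\Delta).
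$$
As $\Delta$ acts properly and cocompactly on $X$, the displacement of $\Phi(o)$ under $\overline\rho(g)$ grows at least linearly with the word length of $g$. Since $\overline\rho=\mu\circ\iota$, the same displacement is at most a constant times the word length of $\iota(g)$ in $\Mod(S_{0,5})$. So $\iota$ is a quasi-isometric embedding. Its kernel is a finite normal subgroup of $\Delta$, and is therefore trivial.
\EPf

\subsection{Conclusion - convex cocompactness}

\begin{proposition}\label{prop:pa}
If $g\in\Delta$ has infinite order, then $\iota(g)$ is pseudo-Anosov.
\end{proposition}

\Pf
Suppose not. The class $\iota(g)$ has infinite order, so it is reducible by the Nielsen--Thurston classification. Some power $\iota(g^k)$ with $k\geqslant1$ then fixes an essential simple closed curve, and commutes with the Dehn twist about it. By Theorem~\ref{thm:dm}, $\overline\rho(g^k)$ commutes with a complex reflection in the mirror of a root $\br$. Hence $\rho(g^k)\br=\epsilon\br$ with $|\epsilon|=1$.

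The function $f=|t|$ attached to $\br$ is thus invariant under $g^k$. By Proposition~\ref{prop:root} and Lemma~\ref{lem:morse}(2), it attains its minimum on a non-empty finite set of vertices. So $g^k$ preserves this set. Since $\Delta$ acts properly on $X$, the element $g$ has finite order, a contradiction.
\EPf

Let $\Delta_0$ be a torsion-free, orientation preserving subgroup of finite index in $\Delta$. It is the fundamental group of a closed orientable surface of genus at least two. By Propositions~\ref{prop:undist} and~\ref{prop:pa} and Theorem~\ref{thm:bbkl}, the group $\iota(\Delta_0)$ is convex cocompact. Hence so is $\iota(\Delta)$. This proves Theorem~\ref{thm:main}.

\section{Branched covers and surface bundles}\label{sec:covers}

\subsection{Lifting convex cocompact subgroups}

We regard punctures as marked points, and denote by $Q\subset S^2$ the five marked points of $S_{0,5}$. The construction in the next lemma is standard; branched covers are used for the same purpose in~\cite{kl}.

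\begin{lemma}\label{lem:cover}
Let $p:S_g\to S^2$ be a branched cover that is unramified outside $p^{-1}(Q)$. Let $P\subset p^{-1}(Q)$ be a set of $n$ points containing all the unramified points of $p^{-1}(Q)$, and assume that $3g-3+n\geqslant2$. Then every torsion-free convex cocompact subgroup $G<\Mod(S_{0,5})$ has a subgroup of finite index that is isomorphic to a convex cocompact subgroup of $\Mod(S_{g,n})$.
\end{lemma}

\Pf
A quadratic differential with at most simple poles in $Q$ pulls back to one that is holomorphic at the ramification points. The pullback therefore has at most simple poles, all in $P$. It follows that Teichm\"uller maps lift to Teichm\"uller maps. So pulling back complex structures gives an isometric embedding $p^*:\T(S_{0,5})\to\T(S_{g,n})$, which takes geodesics to geodesics.

There are finitely many covers of a given degree, and finitely many choices of $P$ in each. Hence the elements of $G$ that have a lift preserving $P$ form a subgroup $G_1$ of finite index. Let $\widetilde G<\Mod(S_{g,n})$ be the group of all these lifts. It preserves the image of $p^*$, and acts on it through a surjection $\widetilde G\to G_1$ with finite kernel. The orbit of a point of this image is quasiconvex, so $\widetilde G$ is convex cocompact. Finally, mapping class groups are virtually torsion-free. A torsion-free subgroup of finite index in $\widetilde G$ maps isomorphically onto a subgroup of finite index in $G_1$.
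\EPf

\subsection{Proof of Theorems~\ref{thm:all} and~\ref{thm:bundle}}

If $3g-3+n\leqslant1$, then $\Mod(S_{g,n})$ is finite or virtually free, so it contains no closed hyperbolic surface group. The case $(g,n)=(0,5)$ is given by $\iota(\Delta_0)$. In the remaining cases we apply Lemma~\ref{lem:cover} to $G=\iota(\Delta_0)$, and we only have to find a suitable cover.

A connected cover of degree $d$ is specified by five permutations with product $1$ that generate a transitive subgroup of the symmetric group on $d$ letters. Let $T$ be their total number of cycles, including fixed points, and let $U$ be their total number of fixed points. By the Riemann--Hurwitz formula, the genus is determined by $T=3d+2-2g$. A set $P$ as in Lemma~\ref{lem:cover} exists whenever $U\leqslant n\leqslant T$.

In Table~\ref{tab:covers}, $c$ is a $d$-cycle, and $x,y$ generate the Klein four-group acting on itself. The permutation $a$ is chosen as follows:
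\begin{itemize}
\item in row 2, it is a $(g+1)$-cycle;
\item in row 3, it has $(g-1)/2$ cycles and no fixed point;
\item in row 4, it is a product of $g/2$ disjoint transpositions;
\item in row 5, it has $g/2-2$ cycles and no fixed point.
\end{itemize}
In rows 3 to 5 the degree is odd, so $c^{-2}$ is again a $d$-cycle. In rows 1 and 2, the intervals $[U,T]$ contain all the stated values of $n$ as $d$ varies. The table covers every remaining pair $(g,n)$, which proves Theorem~\ref{thm:all}.

\begin{table}[htbp]
$$
\begin{array}{|c|l|c|l|c|c|}\hline
 & (g,n) & d & \hbox{Permutations} & U & T\\ \hline
1 & g=0,\ n\geqslant6 & \geqslant2 & c,\,c^{-1},\,1,\,1,\,1 & 3d & 3d+2\\
2 & g\geqslant1,\ n\geqslant g+1 & \geqslant g+1 & c,\,c^{-1},\,a,\,a^{-1},\,1 & 3d-2g-2 & 3d-2g+2\\
3 & g\geqslant3\hbox{ odd},\ n\leqslant g & g & c,\,c,\,c^{-2},\,a,\,a^{-1} & 0 & g+2\\
4 & g\geqslant2\hbox{ even},\ 2\leqslant n\leqslant g & g+1 & c,\,c,\,c^{-2},\,a,\,a^{-1} & 2 & g+5\\
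5 & g\geqslant6\hbox{ even},\ n\leqslant1 & g-1 & c,\,c,\,c^{-2},\,a,\,a^{-1} & 0 & g-1\\
6 & g=4,\ n\leqslant1 & 4 & c,\,c,\,c,\,c^{-1},\,c^2 & 0 & 6\\
7 & g=2,\ n\leqslant1 & 4 & x,\,x,\,x,\,y,\,xy & 0 & 10\\ \hline
\end{array}
$$
\caption{Covers of the sphere, unramified away from five points.}\label{tab:covers}
\end{table}

Now let $g\geqslant2$. By Theorem~\ref{thm:all}, there is a closed orientable surface $B$ of genus at least two and an isomorphism from $\pi_1(B)$ onto a convex cocompact subgroup $G<\Mod(S_g)$. This isomorphism is the monodromy of an $S_g$-bundle over $B$, whose total space has fundamental group $E_G$. That group is Gromov hyperbolic by Theorem~\ref{thm:ham}, which proves Theorem~\ref{thm:bundle}.

\section{Appendix: numerical data}\label{sec:data}

The following rounded values are enough to check every inequality in the text:
$$
\varphi=1.61803,\quad N=6.23607,\quad b=8.47214,\quad \kappa=0.44171,\quad \lambda=0.79118 .
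$$
The entries of Table~\ref{tab:G} come from the values below.
$$
\begin{array}{|c|c|c|c|c|}\hline
j & G & 2|\alpha| & \delta & \beta\\ \hline
2 & 22.8713\pm5.9309\,i & 0.6575 & 3.1180 & 0.0773\\
3 & 41.1246 & 0.3908 & 1.0746 & 0.0461\\
4 & 56.2599\pm3.6655\,i & 0.2891 & 0.2076 & 0.0341\\
5 & 61.3050 & 0.2667 & 0.0232 & 0.0315\\ \hline
\end{array}
$$
As a test of~\eqref{eq:tri}, take the root $(1,0,0)$. Its values at $o$, $s_3o$ and $s_1s_3o$ are $1$, $\varphi^2u^2$ and $1-\varphi\varpi\overline u$. Their squared moduli add up to $19.944$, and their sum has squared modulus $31.034$. Indeed $19.944-31.034\,\kappa=6.236$.

\end{document}
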